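# Planar Reachability and Edit Distance in Polynomial Time and $n^\varepsilon$ Space

Claude

*Autonomous unpublished manuscript*

**Abstract.** For every $\varepsilon>0$, we solve reachability in directed planar graphs deterministically in polynomial time and $O(n^\varepsilon)$ space. The best previous space bound was $\tilde O(\sqrt n)$. The result extends to shortest paths with possibly negative weights, and to every graph class that excludes a fixed minor. We also compute edit distance and the length of a longest common subsequence exactly in time $n^{O(1/\varepsilon)}$ and space $O(n^\varepsilon)$. For these two problems it was open whether polynomial time is possible with space $O(n^{1-\delta})$ for any $\delta>0$.

## 1. Introduction

Algorithms have read-only input and write-only output, and space means bits of working memory. Connectivity, components, spanning trees and minors of a digraph refer to its underlying undirected graph.

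### Previous results

Directed reachability can be solved in $O(\log^2 n)$ space and $n^{O(\log n)}$ time [1]. In polynomial time, the best known space bound is $n/2^{\Theta(\sqrt{\log n})}$ [2]. For more structured problems, the best previous polynomial-time bounds that I know of are as follows.

| Problem | Space | Source |
|---|---|---|
| Planar reachability | $\tilde O(n^{1/2})$ | Asano et al. [4], after Imai et al. [3] |
| Grid reachability ($n$ vertices) | $O(n^{1/4+\varepsilon})$ | Jain, Tewari [5] |
| Bounded-genus reachability | $\tilde O(n^{1/2})$ | Gupta, Jain, Tewari [6] |
| $H$-minor-free reachability, given a decomposition | $\tilde O(n^{2/3})$ | Chakraborty et al. [7] |
| Planar shortest paths, negative cycles, bipartite perfect matching | $O(n^{1/2+\varepsilon})$ | Chakraborty, Tewari [8] |
| Edit distance, longest common subsequence (LCS) | $n/2^{\Theta(\sqrt{\log n})}$ | Kiyomi, Horiyama, Otachi [9] |
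| Longest increasing subsequence (LIS) | $\sqrt n/2^{\Theta(\sqrt{\log n})}$ | [11], after Kiyomi et al. [10] |

Space $O(n^\varepsilon)$ was known in special cases, notably for unweighted reachability in *layered* planar graphs [12]. Whether edit distance and LCS admit polynomial time with $O(n^{1-\delta})$ space was asked in [9, 13]. The bound of [9] is still listed as the frontier in [14].

### New results

**Theorem 1.** Fix a graph $H$ and $\varepsilon>0$. There is a deterministic polynomial-time, $O(n^\varepsilon)$-space algorithm for the following task. The input is an $H$-minor-free digraph with $n$ vertices and integer arc weights of $n^{O(1)}$ bits. The algorithm decides whether there is a negative cycle. If there is none, it outputs, for all $s,t$, a shortest $s$–$t$ path or the answer that $t$ is unreachable from $s$. No embedding or decomposition is required as input.

In particular, planar, grid and bounded-genus reachability can be solved in polynomial time and $O(n^\varepsilon)$ space.

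For string problems we give a separate algorithm with an explicit tradeoff. An *alignment grid* has vertices $(i,j)$ for $0\le i,j\le n$, and arcs from $(i,j)$ to $(i+1,j)$, $(i,j+1)$ and $(i+1,j+1)$. Its weights are $O(\log n)$-bit integers, computable from the input in $O(\log n)$ space.

**Theorem 2.** For every integer $1\le k\le\log n/\log\log n$, distances in an alignment grid can be computed deterministically in time $n^{O(k)}$ and space $O(k^2n^{3/k}\log n)$.

**Corollary 3.** Fix $0<\varepsilon<1$.

1. Edit distance, LCS length, LIS length, and dynamic time warping with $O(\log n)$-bit integer costs can be computed in time $n^{O(1/\varepsilon)}$ and space $O(n^\varepsilon)$.
2. Perfect matchings in bipartite planar graphs, and maximum $s$–$t$ flows in planar digraphs with $O(\log n)$-bit integer capacities, can be computed in polynomial time and $O(n^\varepsilon)$ space.

Thus every space bound in the table drops to $O(n^\varepsilon)$. The exponent of the running time grows as $\varepsilon$ decreases, and it is very large in Theorem 1. We do not obtain polynomial time with polylogarithmic space, or any improvement for general digraphs.

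### The idea

The starting point is Volkov's monotone circuit for reachability [15], which combines two reductions.

- A long path is replaced by a few *waypoints*, joined by a subroutine for short paths.
- The vertex set is replaced by a small family of much smaller sets, one of which contains all the waypoints. One tries each set and recurses, so the choice is paid for once per path instead of once per waypoint.

Volkov's family is fixed in advance. We compute the smaller sets from the shortest paths found so far. In an alignment grid these paths do not cross, which keeps the family small (Section 2).

In a planar graph, the smaller sets are the components left by deleting a few paths of a partial shortest-path tree, as in Lipton–Tarjan [16] and Thorup [17]. These paths may have far more than $\sqrt n$ vertices, but we store only their waypoints (Section 4). This avoids the $\sqrt n$ cost of storing a separator. As in [3, 12], the recursion has constant depth, which keeps the time polynomial.

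## 2. Alignment grids

Put $b=\lceil (n+1)^{1/k}\rceil$. A matrix $c$ indexed by $\{0,\dots,n\}$ is *Monge* if
$$c(x,y)+c(x',y')\le c(x,y')+c(x',y)\qquad\text{whenever } x\le x',\ y\le y'.$$

Let $c_1,\dots,c_\ell$, with $\ell\le b$, be Monge matrices whose $O(\log n)$-bit entries are given by an oracle. A *box* is a product $I_0\times\dots\times I_t$ of nonempty intervals in $\{0,\dots,n\}$, where $t\le\ell$. The cost of a point is
$$\operatorname{cost}(x_0,\dots,x_t)=\sum_{j=1}^t c_j(x_{j-1},x_j).$$
Order points by cost, breaking ties lexicographically. Let $\operatorname{opt}(B)$ be the best point of a box $B$.

**Lemma 4.** The point $\operatorname{opt}(B)$ can be computed with $n^{O(1)}$ time and oracle queries, in space $O(kb^3\log n)$. The exponent does not depend on $k$.

*Proof.* Say that a box has *level* $a$ if each of its intervals has at most $b^a$ elements. Every box has level $k$, and a box of level $0$ is a single point.

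Let $B=I_0\times\dots\times I_t$ have level $a\ge1$. Cut each $I_j$ into at most $b$ intervals, called blocks, with at most $b^{a-1}$ elements each. An *$i$-cell* is a product of one block from each of $I_0,\dots,I_i$. For $y\in I_i$ put
$$\pi_i(y)=\operatorname{opt}(I_0\times\dots\times I_{i-1}\times\{y\}).$$
Let $\mathcal F_i$ be the family of $i$-cells that contain some $\pi_i(y)$.

*The family is small.* Let $y\le y'$, and put $\pi=\pi_i(y)$ and $\rho=\pi_i(y')$. Write $\wedge$ and $\vee$ for coordinatewise minimum and maximum. The Monge inequalities give
$$\operatorname{cost}(\pi\wedge\rho)+\operatorname{cost}(\pi\vee\rho)\le\operatorname{cost}(\pi)+\operatorname{cost}(\rho).$$
The point $\pi\vee\rho$ ends in $y'$, so it costs at least as much as $\rho$. Hence $\pi\wedge\rho$ costs at most as much as $\pi$. It also ends in $y$ and is lexicographically at most $\pi$, so it equals $\pi$.

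Thus every coordinate of $\pi_i(y)$ is nondecreasing in $y$, and changes block at most $b-1$ times. Therefore
$$|\mathcal F_i|\le1+(i+1)(b-1)\le b^2 .$$
Moreover, the values $y$ for which $\pi_i(y)$ lies in a given cell form an interval.

*Computing the family.* The family $\mathcal F_0$ consists of the blocks of $I_0$. Suppose that $\mathcal F_i$ is stored.

Deleting the last coordinate of $\pi_{i+1}(y)$ leaves a point of the form $\pi_i(x)$, since otherwise replacing this prefix would give a better point. So $\pi_{i+1}(y)$ is the best of the points
$$\operatorname{opt}(C\times\{y\}),\qquad C\in\mathcal F_i .$$
It can therefore be evaluated with at most $b^2$ recursive calls on boxes of level $a-1$. Binary search for the ends of the intervals of $y$ finds $\mathcal F_{i+1}$ with $O(b^2\log n)$ evaluations. We then discard $\mathcal F_i$.

At the end, $\operatorname{opt}(B)$ is the best of the points $\operatorname{opt}(C)$ with $C\in\mathcal F_t$.

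*Resources.* One invocation stores $O(b^3\log n)$ bits and makes $O(b^5\log n)$ recursive calls. The depth is $k$. Since $b^k\le2^k(n+1)$ and $(\log n)^k\le n$, the total number of calls is $n^{O(1)}$. ∎

**Proof of Theorem 2.** Let $W$ be the sum of the absolute values of the weights. Add all leftward arcs $(i,j+1)\to(i,j)$, with weight $2W+1$. This creates no negative cycle and changes no finite distance. Distances within a row are computable in logarithmic space.

For $i<i'$, let $d_{i,i'}(x,y)$ be the distance from $(i,x)$ to $(i',y)$, which is now finite. This matrix is Monge, by a standard argument [18]. Indeed, let $x\le x'$ and $y\le y'$. Shortest paths from $(i,x)$ to $(i',y')$ and from $(i,x')$ to $(i',y)$ stay between rows $i$ and $i'$. By planarity they share a vertex, and exchanging their tails gives the inequality.

If $i'-i=1$, compute $d_{i,i'}(x,y)$ in logarithmic space by trying each arc between the two rows.

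If $1<i'-i\le b^a$, cut the strip into $\ell\le b$ strips of height at most $b^{a-1}$. Apply Lemma 4 to their distance matrices and the box $\{x\}\times\{0,\dots,n\}^{\ell-1}\times\{y\}$, answering oracle queries recursively. The optimal cost is $d_{i,i'}(x,y)$.

This recursion has depth at most $k$. Each level multiplies the time by $n^{O(1)}$ and adds $O(kb^3\log n)$ space. ∎

**Proof of Corollary 3(1).** The usual dynamic programs for edit distance, LCS and dynamic time warping are distance computations in alignment grids. For LCS, give matching diagonals weight $-1$ and all other arcs weight $0$. LIS is the LCS of the sequence with the sorted list of its distinct values, and that list is computable in logarithmic space. Take $k=\lceil4/\varepsilon\rceil$. ∎

## 3. Conventions for Theorem 1

Fix $H$ and an integer $k>2/\varepsilon$. From now on, constants may depend on both. Let $G_0$ be the input digraph, on vertex set $\{1,\dots,n\}$, and put $b=\lceil n^{1/k}\rceil$. All digraphs passed to subroutines are induced subgraphs of $G_0$. The parameters $n$ and $b$ never change.

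### Cheap procedures

Call a procedure *cheap* if it runs in time $n^{O(1)}$ and space $O(b^2\log n)$. Its input and output may have polynomial length. Since $b^2\log n=O(n^\varepsilon)$, it suffices to give a cheap procedure for Theorem 1. We use three standard facts.

1. **Logarithmic-space computations are cheap.** These include adding lists of binary numbers and comparing the sums. By Reingold's theorem [19], they also include finding components and rooted spanning trees of undirected graphs.
2. **A composition of a constant number of cheap procedures is cheap.** Intermediate outputs are not stored. Each bit is recomputed when needed, so the times multiply and the spaces add.
3. **A loop with polynomially many cheap iterations is cheap**, provided that only $O(b^2\log n)$ bits are kept between iterations. For example, we can select the best item of a polynomially long list by storing its index.

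### Unique shortest paths

Paths are simple, and a single vertex is a *trivial* path. We may assume that $G_0$ has no loops or parallel arcs.

Add $2^{-((u-1)n+v)}$ to the weight of each arc $uv$. Different arc sets receive different total increments, all less than $1$. So this does not change which cycles are negative, and a shortest path for the new weights is also shortest for the old ones. Long weights cause no difficulty, because we never store a weight.

If $G_0$ has no negative cycle, then in each subgraph $G$ the shortest $u$–$v$ path is unique whenever $v$ is reachable from $u$. Denote it by $\pi_G(u,v)$. Subpaths of shortest paths are shortest. A shortest path remains shortest in every subgraph that contains it.

### Tables

A *table* for $G$ assigns to each pair $(u,v)$ either a directed $u$–$v$ path in $G$ or nothing. The entry for $(u,u)$ is the trivial path.

A table is *$h$-exact* if its entry for $(u,v)$ is $\pi_G(u,v)$ whenever that path exists and has at most $h$ arcs. It is *exact* if it is $n$-exact.

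If $G_0$ has a negative cycle, we regard every table as $h$-exact for all $h$. We may therefore assume that there is no negative cycle when proving exactness. Our resource bounds, and our claims that a procedure does not fail, will not use this assumption.

Tables are intermediate outputs in the sense of fact 2. They are never stored.

**Lemma 5 (restoring a few vertices).** Given $G$, a set $Y$ of $O(b)$ vertices, and an exact table for $G-Y$, one can cheaply compute an exact table for $G$.

*Proof.* Treat each pair $s,t$ separately, and put $Y'=Y\cup\{s,t\}$. For distinct $x,y\in Y'$, let the *link* $L(x,y)$ be the lightest $x$–$y$ path of the form $eRe'$, if there is one. Here $e,e'$ are arcs, $R$ is a table entry, and any of the three may be omitted. Links are cheaply computable.

Cut $\pi_G(s,t)$ at its vertices in $Y'$. Each piece is a shortest path whose interior is empty or is a shortest path of $G-Y$. So each piece is a link.

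Now run Bellman–Ford on the links. For each $y\in Y'$, keep at most one $s$–$y$ path made of links, stored as its list of at most $|Y'|$ junctions. Initially only $s$ has a path, the trivial one. In each round, for all $x,y$, extend the path of $x$ by $L(x,y)$. Keep the result for $y$ if it is a path and is lighter than the current one, or if it is a path and $y$ has none.

By induction, after $j$ rounds the end of the $j$th piece of $\pi_G(s,t)$ holds its shortest path. So $|Y'|$ rounds suffice. The stored state has $O(b^2\log n)$ bits. ∎

## 4. From short paths to longer paths

A *root path* in a rooted forest is the path from a vertex to the root of its tree.

**Definition.** A connected graph $G$ is *$(q,m)$-splittable* if the following holds for every rooted spanning tree $T$ and every $K\subseteq V(G)$. There is a union $X$ of at most $q$ root paths of $T$ such that each component of $G-X$ contains at most $\max(m,|K|/2)$ vertices of $K$.

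Throughout, $q$ is a constant. Section 5 shows that connected planar graphs are $(3,m)$-splittable for every $m$.

**Lemma 6.** There is a cheap procedure that takes a connected graph $G$ with at most $bm$ vertices and a rooted spanning tree $T$. It either fails or returns at most $2qb$ vertices such that deleting their root paths leaves components with at most $m$ vertices each. It does not fail if $G$ is $(q,m)$-splittable.

*Proof.* Keep a list of vertices, initially empty, and let $X$ be the union of their root paths. While $G-X$ has a component $K$ with $|K|>m$, search all sets of at most $q$ vertices for one whose root paths satisfy the definition for $K$. Append it to the list, or fail if there is none.

A component $K'$ processed after $K$ is either disjoint from $K$ or contained in it. In the second case $|K'|\le|K|/2$, because $|K'|>m$. So for each $j\ge0$, the processed components with sizes in $(2^jm,2^{j+1}m]$ are pairwise disjoint, and there are at most $b/2^j$ of them. Hence there are at most $2b$ iterations. ∎

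The next lemma is the main step.

**Lemma 7 (extension).** Suppose that exact tables can be computed cheaply for all induced subgraphs of $G_0$ whose components have at most $m$ vertices. Then there is a cheap procedure with the following behavior.

Its input is a connected induced subgraph $G$ with at most $bm$ vertices, an integer $1\le h\le b^k$, and an $h$-exact table $D$ for $G$. It either fails or returns a $bh$-exact table for $G$. It does not fail if $G$ is $(q,m)$-splittable.

*Proof.* Treat each source $s$ separately. Write $\pi(v)=\pi_G(s,v)$. Let $U_r$ be the set of vertices $v$ for which $\pi(v)$ exists and has at most $r$ arcs. Fix a spanning tree $T_0$ of $G$, rooted at $s$ and computable in logarithmic space. This tree ignores arc directions.

Call a directed path *admissible* if

- it starts at $s$ and has at most $bh$ arcs, and
- each of its subpaths with at most $h$ arcs is the entry of $D$ for its endpoints.

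Admissibility can be tested cheaply. Since $D$ is $h$-exact, $\pi(v)$ is admissible for every $v\in U_{bh}$.

The *waypoints* of an admissible path are its vertices in positions $0,h,2h,\dots$ and its last vertex. There are at most $b+1$ of them. The path can be recovered cheaply from its waypoints and $D$.

A *labelling* $\lambda$ assigns to some vertices $v$ an admissible $s$–$v$ path $\lambda(v)$, with $\lambda(s)$ trivial. It is *$r$-correct* if $\lambda(v)=\pi(v)$ for all $v\in U_r$. A labelling is too large to store. We define two cheap procedures that convert between labellings and short *sketches*.

**Compress$(\lambda)$.** Let $C$ be the set of vertices $v$ such that $\lambda(v)$ is defined and, for each $u$ on $\lambda(v)$, the prefix of $\lambda(v)$ ending at $u$ equals $\lambda(u)$. If $v\in C$, then every vertex of $\lambda(v)$ is in $C$. So these paths form a tree on $C$ rooted at $s$.

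Extend this tree by giving each vertex outside $C$ its parent in $T_0$. For any $v$, let $c(v)$ be the first vertex of $C$ on the $T_0$-path from $v$ to $s$. Following parents from $v$ leads along $T_0$ to $c(v)$, and then backwards along $\lambda(c(v))$ to $s$. So we obtain a spanning tree $T$, and
$$\text{the vertices of $C$ on the root path of $v$ in $T$ are exactly those of }\lambda(c(v)).\tag{1}$$

Apply Lemma 6 to $T$, and fail if it fails. Otherwise it returns $v_1,\dots,v_t$ with $t\le2qb$. The sketch lists each $v_j$ together with the waypoints of $P_j=\lambda(c(v_j))$. It has $O(b^2\log n)$ bits.

Let $X$ be the union of the root paths of $v_1,\dots,v_t$ in $T$. The $j$th root path consists of $P_j$ and the $T_0$-path from $v_j$ to the end of $P_j$. Hence $X$ is cheaply computable from the sketch, $D$ and $T_0$, *without access to $\lambda$*.

**Expand$(\sigma)$.** Recover $X$ and the paths $P_j$ from the sketch $\sigma$. The components of $G-X$ have at most $m$ vertices, so by hypothesis we can cheaply compute an exact table $Q$ for $G-X$.

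A *candidate* is an admissible path of the form $P\,e\,R\,e'$, where

- $P$ is the trivial path at $s$ or a prefix of some $P_j$,
- $e$ and $e'$ are arcs of $G$, and $R$ is an entry of $Q$,
- any of $e,R,e'$ may be omitted.

There are polynomially many candidates. Label each vertex with the lightest candidate ending there, if there is one.

**Claim.** If $\lambda$ is $r$-correct, $r<bh$, and Compress$(\lambda)$ returns $\sigma$, then Expand$(\sigma)$ is $(r+1)$-correct.

Prefixes of shortest paths are shortest, so $U_r\subseteq C$. By (1), each $x\in X\cap U_r$ lies on some $P_j$. By the definition of $C$, the prefix of $P_j$ ending at $x$ is $\lambda(x)=\pi(x)$. Thus
$$\pi(x)\text{ is a prefix of some }P_j\qquad\text{for every }x\in X\cap U_r.\tag{2}$$

Now let $v\in U_{r+1}$ with $v\neq s$. Write $\pi(v)=\pi(u)\,e'$, where $u\in U_r$ and $e'$ is an arc. There are two cases.

- If $\pi(u)$ avoids $X$, it is an entry of $Q$.
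- Otherwise, let $x$ be its last vertex in $X$. Then $x\in U_r$, so (2) applies to $\pi(x)$. The rest of $\pi(u)$ is either empty or an arc followed by a shortest path that avoids $X$. That path is an entry of $Q$.

In both cases $\pi(v)$ has the required form. It is admissible, so it is a candidate, and it is the lightest path ending at $v$. This proves the claim.

**The loop.** Let $\lambda_0$ label only $s$. It is $0$-correct. Compute
$$\sigma_0=\text{Compress}(\lambda_0),\qquad \sigma_{r}=\text{Compress}(\text{Expand}(\sigma_{r-1}))\quad(1\le r<bh).$$
By the claim, Expand$(\sigma_{bh-1})$ is $bh$-correct. It is row $s$ of the required table.

Each iteration is one fixed composition of cheap procedures, applied to $G$, $D$, $s$ and the stored sketch. The new sketch is written to memory and the old one is erased, so the iterations do not nest. There are at most $b^{k+1}=n^{O(1)}$ iterations, and the loop is cheap. Failure can occur only in Lemma 6. ∎

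## 5. Splittable graphs

This section is purely combinatorial. The algorithm never computes the embeddings or decompositions used here.

We use three standard properties of a tree decomposition of a graph $G$.

- Every clique lies in some bag.
- The bags that meet a connected subgraph form a subtree.
- For every $K\subseteq V(G)$, some bag $B$ is *balanced for $K$*: each component of $G-B$ contains at most $|K|/2$ vertices of $K$.

The next two proofs adapt the tree–cotree argument of Eppstein [20] and the treatment of vortices in [21, 22]. We give the details because we need them for arbitrary spanning trees.

**Lemma 8.** Let $J$ be a graph of Euler genus at most $g$, and let $F$ be a rooted spanning forest of $J$ with at most $\rho$ trees. Then $J$ has a tree decomposition in which each bag is covered by at most $2g+2\rho+1$ root paths of $F$.

*Proof.* Components can be treated separately, so assume that $J$ is simple and connected and has an edge. Take a cellular embedding in a surface of Euler genus $g'\le g$. Put a new vertex in each face and join it to every corner of that face, so that all faces become triangles. Attach each new vertex to $F$ as a leaf. It suffices to treat this larger graph, since the new vertices can be deleted from the bags afterwards.

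Extend $F$ to a spanning tree using at most $\rho-1$ edges. The duals of the remaining edges connect all the faces. Choose a spanning tree $T^*$ of the dual graph among them. By Euler's formula, exactly $g'$ edges are used by neither tree. Call an edge *special* if it is neither in $F$ nor dual to an edge of $T^*$. There are at most $g+\rho-1$ special edges.

The decomposition tree is $T^*$. The bag of a triangle is the union of the root paths of its three corners and of all ends of special edges. This uses at most $2g+2\rho+1$ root paths, and every edge lies in a bag.

It remains to show that the bags containing a vertex $v$ form a subtree. Let $F_v$ be the subtree of $F$ consisting of $v$ and its descendants. If a special edge has an end in $F_v$, then $v$ is in every bag.

Otherwise, $v$ is in the bags of exactly those triangles that have a corner in $F_v$. The boundary of a thin disc around $F_v$ is a closed curve that visits exactly these triangles. It crosses the parent edge of $v$ once, if that edge exists. Every other edge it crosses is dual to an edge of $T^*$. Cutting the curve at the parent edge therefore gives a walk in $T^*$ through exactly these triangles. ∎

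Taking $g=0$, $\rho=1$ and a balanced bag shows that **every connected planar graph is $(3,m)$-splittable**. The rest of this section is needed only for nonplanar graphs.

An *adhesion set* of a tree decomposition is the intersection of two adjacent bags. The *torso* of a bag is the subgraph it induces, with each of its adhesion sets made into a clique.

**Graph minor structure theorem** (Robertson and Seymour [23]; see [22] for this form). For every $H$ there is an integer $p\ge1$ such that every $H$-minor-free graph has a tree decomposition with the following properties. Adhesion sets have at most $p$ vertices. From each torso one can delete a set $Z$ of at most $p$ vertices to obtain a graph $J=J_0\cup J_1\cup\dots\cup J_t$, with $t\le p$, where:

- $J_0$ is embedded in a surface of Euler genus at most $p$, and $J_1,\dots,J_t$ are pairwise vertex-disjoint.
- There are disjoint closed discs $\Delta_1,\dots,\Delta_t$ whose interiors avoid $J_0$. The boundary of $\Delta_i$ meets $J_0$ exactly in $V(J_0)\cap V(J_i)=\{x_{i,1},\dots,x_{i,\ell_i}\}$, in this cyclic order.
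- For $i\ge1$, the graph $J_i$ has a path decomposition $(B_{i,1},\dots,B_{i,\ell_i})$ with $x_{i,j}\in B_{i,j}$ and $|B_{i,j}|\le p$.

Fix this $p$, and put $q=(6p+1)(p+1)$.

**Lemma 9.** Let $A$ be a connected $H$-minor-free graph. Suppose that for every set $S$ of at most $p$ vertices, $A-S$ has at most one component with more than $m$ vertices. Then there is a set $Z$ of at most $p$ vertices such that every component of $A-Z$ is $(q,m)$-splittable.

*Proof.* **Step 1: a central bag.** Take the decomposition given by the structure theorem. For each edge of its tree, with adhesion set $S$, orient the edge towards the side containing the component of $A-S$ with more than $m$ vertices. If there is no such component, orient it arbitrarily. Let $B$ be the bag of a sink.

Each component $M$ of $A-B$ is a component of $A-S$ for some adhesion set $S$ of $B$, and lies on the side away from $B$. Hence
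$$|M|\le m,\quad\text{and the neighbors of $M$ form a clique of size at most $p$ in the torso of $B$.}\tag{3}$$

Let $Z$ and $J$ be as in the structure theorem for this torso. Let $G$ be a component of $A-Z$, let $T$ be a rooted spanning tree of $G$, and put $W=V(G)\cap B$. The components of $G-W$ are components of $A-B$. If $W$ is empty, then $G$ has at most $m$ vertices and we are done.

**Step 2: projecting the tree.** Define a rooted forest $F$ on $W$ by letting the parent of $v$ be its nearest proper $T$-ancestor in $W$. The $T$-path between these two vertices is either an edge or has its interior in one component of $G-W$. So (3) shows that $F\subseteq J[W]$.

If the root of $T$ is in $W$, then $F$ is a single tree. Otherwise, every root of $F$ is a neighbor of the component of $G-W$ that contains the root of $T$. In both cases $F$ has at most $p$ trees. Every root path of $F$ is covered by a root path of $T$.

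**Step 3: decomposing $J[W]$.** Call the $x_{i,j}$ *boundary vertices*. Take the subgraph of $J_0$ induced by $W\cap V(J_0)$ and all boundary vertices. Inside each $\Delta_i$, draw the path $x_{i,1}\cdots x_{i,\ell_i}$ and a new vertex $z_i$ adjacent to all its vertices. The resulting graph $J'$ has Euler genus at most $p$.

Define a spanning forest $F'$ of $J'$. Each $z_i$ is a root and is the parent of all the $x_{i,j}$. Every other vertex keeps its parent in $F$, if it has one. This is possible because all edges of $J$ at such a vertex belong to $J_0$.

The forest $F'$ has at most $2p$ trees. Each of its root paths contains at most one boundary vertex and at most one $z_i$, and its remaining vertices lie on one root path of $F$.

By Lemma 8, $J'$ has a tree decomposition whose bags are each covered by $6p+1$ root paths of $F'$. Add $B_{i,j}$ to each bag that originally contains $x_{i,j}$. Then delete all vertices outside $W$.

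Every vertex and edge of $J[W]$ now lies in a bag. For $u\in V(J_i)\cap W$ with $i\ge1$, the vertices $x_{i,j}$ with $u\in B_{i,j}$ form a path in $J'$, so the bags containing $u$ form a subtree. We therefore have a tree decomposition of $J[W]$. Each bag gained at most $(6p+1)p$ vertices, so it is covered by $q$ root paths of $T$.

**Step 4: decomposing $G$.** For each component $M$ of $G-W$, its neighborhood $N_G(M)$ is a clique of $J[W]$, so it lies in some bag. Attach a new leaf bag $M\cup N_G(M)$ there. This gives a tree decomposition of $G$.

Given $K\subseteq V(G)$, take a bag balanced for $K$. If it comes from Step 3, let $X$ be the union of the $q$ root paths that cover it.

If it is $M\cup N_G(M)$, let $X$ be the union of the root paths of the at most $p$ vertices of $N_G(M)$. Each component of $G-X$ then either lies inside $M$ or avoids the balanced bag.

In both cases, each component of $G-X$ contains at most $\max(m,|K|/2)$ vertices of $K$. ∎

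## 6. Proof of Theorem 1

We prove the following statement by induction on $a=0,\dots,k$.

> There is a cheap procedure that computes an exact table for every induced subgraph $G$ of $G_0$ whose components have at most $b^a$ vertices.

The case $a=0$ is trivial. Let $a\ge1$ and $m=b^{a-1}$. The induction hypothesis is exactly the hypothesis of Lemma 7. Components can be treated separately, so assume that $G$ is connected and has at most $bm$ vertices.

**Removing small separators.** Start with $Y=\varnothing$. Search exhaustively for a component $A$ of $G-Y$ and a set $S\subseteq V(A)$ with $|S|\le p$ such that $A-S$ has at least two components with more than $m$ vertices. If there is such a pair, add $S$ to $Y$ and repeat.

Each iteration increases the number of components of $G-Y$ with more than $m$ vertices, and that number is less than $b$. So $|Y|\le pb$, and the loop is cheap. When it ends, every component $A$ of $G-Y$ satisfies the hypothesis of Lemma 9.

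**Solving one component $A$.** Try all sets $Z\subseteq V(A)$ with $|Z|\le p$. For each component of $A-Z$, start with the $1$-exact table consisting of its arcs and trivial paths. Apply Lemma 7 successively with $h=1,b,\dots,b^{k-1}$. This is a composition of $k$ cheap procedures.

If no application fails, we obtain an exact table for $A-Z$, because $b^k\ge n$. By Lemma 9, some $Z$ causes no failure. Take the first such $Z$, and use Lemma 5 to obtain an exact table for $A$.

**Combining the components.** These tables together form an exact table for $G-Y$. One more application of Lemma 5 gives an exact table for $G$.

Each induction step uses a constant number of nested compositions and loops, and there are $k$ steps. So the final procedure is cheap. (For planar inputs one can take $q=3$ and $Y=Z=\varnothing$, and the structure theorem is not needed.)

**Negative cycles.** The case $a=k$ gives a table $D$ for $G_0$. Using the original weights $w$, put
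$$\varphi(v)=\min_u w(D(u,v)),$$
where the minimum is over the defined entries. Test whether
$$\varphi(v)\le\varphi(u)+w(uv)\qquad\text{for every arc }uv.\tag{4}$$

If there is no negative cycle, then $\varphi(v)$ is the minimum distance from any vertex to $v$, so (4) holds. Conversely, if (4) holds, summing it around any cycle shows that the cycle is not negative. So the test decides whether there is a negative cycle. If there is none, $D$ is the required output. ∎

**Proof of Corollary 3(2).** We use the reduction of Miller and Naor [24], as in [8]. Treat each component separately, and compute a planar embedding in logarithmic space [19, 25].

View each edge as two opposite darts $d$, with integer capacities $c(d)$. Given integer vertex demands, we seek an antisymmetric integer function $f\le c$ on darts whose net inflows equal the demands. If the demands do not sum to zero, there is none.

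Otherwise, route the demands along a spanning tree, ignoring capacities. This gives a function $f_0$ in logarithmic space. Any other routing differs from $f_0$ by a circulation. The integer circulations of a connected plane graph are exactly the functions $d\mapsto\varphi(\mathrm{right}(d))-\varphi(\mathrm{left}(d))$, where $\varphi$ is an integer function on faces. So we need
$$\varphi(\mathrm{right}(d))\le\varphi(\mathrm{left}(d))+c(d)-f_0(d)\qquad\text{for every dart }d.$$
This is system (4) for a weighting of the planar dual. The algorithm above finds a solution or shows that none exists.

For a bipartite perfect matching, give the two sides demands $-1$ and $1$. Give each dart from the first side to the second capacity $1$, and its reverse capacity $0$. For a maximum flow, use binary search on the flow value. ∎
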